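\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,top=2cm,right=3cm,bottom=2cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\uhp}{\mathfrak{h}}
\newcommand{\Gc}{\Gamma^{\mathrm{cong}}}
\newcommand{\Ta}{\mathrm{Tate}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
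\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Eisenstein classes for noncongruence subgroups]{Eisenstein classes and the Beilinson--Tate conjecture for noncongruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much of the Manin--Drinfeld theorem survives, in each weight at least three, on an arbitrary subgroup $\Gamma$ of finite index in $\SL_2(\ZZ)$. For every prime $p$, the Galois invariant classes in the $p$-adic Eichler--Shimura cohomology of $\Gamma$ are exactly the Eisenstein classes of the congruence closure of $\Gamma$. We deduce the Beilinson--Tate conjecture for all open Kuga--Sato varieties, congruence or not. We also classify the noncuspidal extensions of the trivial representation by a symmetric power that are arithmetic. The main step is a constraint on residues which holds for nonmodular families of elliptic curves as well.
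\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Among the oldest vector valued modular forms with nonunitary monodromy are the Eichler integrals. The integral of a form of weight $k+2$ on a group $\Gamma$ transforms under an extension
\begin{equation}\label{eq:ext}
0\to \Sym^k\to\rho\to 1\to 0 .
\end{equation}
Candelori and Franc \cite{CF} used rank two representations of this kind, twisted by characters, to build indecomposable bundles on modular orbifolds of genus zero. They suggested that the resulting forms may have arithmetic content. The model for such content is the Eisenstein series on a congruence subgroup. In weight two, those with rational constant terms come from modular units, by the theorem of Manin and Drinfeld \cite{Manin}, \cite{Drinfeld}. In higher weight they come from algebraic $K$-theory, through Beilinson's Eisenstein symbol \cite{Beilinson}. In both cases the class of \eqref{eq:ext} is Galois invariant.

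A noncongruence subgroup also has Eisenstein series, but it lacks the Hecke operators that separate them from the cusp forms. In weight two, the Manin--Drinfeld theorem holds for some of these groups and fails for others \cite{Rohrlich}, \cite{Scholl86}. In higher weight the closest earlier work is that of Scholl \cite{Scholl96}, who used vanishing cycles at primes of bad reduction to exhibit failure in examples. Asakura and Sato \cite{Asakura}, \cite{AS} bounded the invariant classes in weight three, for general elliptic surfaces, by $p$-adic Hodge theory at a good prime. They showed in examples that their bound is attained. Computations in \cite{FF} and, to 1500 digits, in \cite{BMR} suggest that noncongruence Eisenstein series usually have transcendental Fourier coefficients. To our knowledge the invariant classes have not been determined for a general $\Gamma$ in any weight.

This paper determines them in all weights $k+2\geq 3$. Let $\Gamma\subseteq\SL_2(\ZZ)$ have finite index, and let $\Gc$ be the smallest congruence subgroup containing it. The space $H_k(\Gamma)=H^1(\Gamma,\Sym^k\QQ_p^2)$ carries an action of the absolute Galois group of a number field, which we twist so that it is trivial on the Eisenstein quotient. Write $H_k(\Gamma)^{\Ta}$ for the classes fixed by an open subgroup. Our main result, Theorem \ref{thm:main}, states that
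\[
H_k(\Gamma)^{\Ta}=H_k(\Gc)^{\Ta}\qquad\text{for all $k\geq 1$ and all primes $p$.}
\]
Thus the Manin--Drinfeld theorem fails in higher weight as completely as it can. This is so even for groups of genus zero, where it holds trivially in weight two. It follows that Beilinson's symbols account for every invariant class. From this we obtain the Beilinson--Tate conjecture, in every bidegree, for the fibre powers of the universal elliptic curve over every modular curve (Theorem \ref{thm:BT}).

In Section \ref{s:eis} we define the residues of a class over an arbitrary finite cover of a modular curve, ramified or not. Section \ref{s:linked} contains the new argument. Call two cusps \emph{linked} if the expansions at them are conjugate over the field generated by the integral $q$-series. We prove that an invariant class has equal residues at linked cusps (Theorem \ref{thm:global}). The reason is that, on the Tate curve, such a class yields functions $f$ for which the symbol $\{f,q\}$ is highly divisible in $K_2$. Tame symbols and intersection theory on a normal surface singularity then force the residues to satisfy a discrete Laplace equation. The idea of looking at primes where cusps meet is Scholl's \cite{Scholl96}. The Tate curve over a two-dimensional local ring is also the setting of \cite{AS}.

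In Section \ref{s:noncong} we use the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT} to show that noncongruence cusps are linked, and we deduce the main results. Section \ref{s:vvmf} returns to vector valued forms. We classify the noncuspidal representations \eqref{eq:ext} that are arithmetic (Theorem \ref{thm:arith}). We do not prove the transcendence suggested by \cite{FF} and \cite{BMR}, but for series with rational constant terms we reduce it to the period conjecture (Proposition \ref{p:periods}). That proposition is the only conditional statement in the paper. Section \ref{s:examples} gives examples, including a family of nonmodular elliptic surfaces.

We close with some notation. Number fields are subfields of $\Qbar\subseteq\CC$, and $G_K$ is the absolute Galois group of $K$. The prime $p$ is arbitrary and fixed. For a ring $R$ we write $R((z))=R[[z]][1/z]$. Finally, $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

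\section{Eisenstein classes}\label{s:eis}

Fix $n\geq 3$. Let $Y(n)$ be the geometrically connected modular curve of full level $n$ over $\QQ(\zeta_n)$, and let $X(n)$ be its compactification. By a \emph{cover} we mean a smooth geometrically connected curve $C$ over a number field $K\ni\zeta_n$, together with a finite morphism $C\to Y(n)_K$. Let $E\to C$ be the pullback of the universal elliptic curve. Every nonisotrivial elliptic surface over $\Qbar$ takes this form after a finite base change.

The points at infinity of $C$ are its \emph{cusps}. We always take $K$ so large that they are rational. We write $e_c$ for the ramification index of a cusp $c$ over $X(n)$. Let $\cT$ be the $p$-adic Tate module of $E$, regarded as a sheaf on $C$, and put $\cV=\cT\otimes\QQ_p$. Set
\[
H_k(C)=H^1\bigl(C_{\Qbar},\Sym^k\cV(1)\bigr).
\]

\begin{dfn}
A \emph{Tate class} in a representation $H$ of $G_K$ is a vector fixed by an open subgroup. The space of Tate classes is denoted by $H^{\Ta}$.
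\end{dfn}

We recall the standard properties of the Tate curve \cite[Chapters 8--10]{KM}. Put $q=z^n$. For each cusp $s$ of $X(n)$, fix a level structure on the Tate curve with parameter $q$ that represents $s$. It defines a morphism
\begin{equation}\label{eq:tate}
\Spec\bigl(\cO_K((z))\otimes\QQ\bigr)\longrightarrow Y(n)_K ,
\end{equation}
which identifies the completion of $K(X(n))$ at $s$ with $K((z))$. Over the source of \eqref{eq:tate} there is an exact sequence
\begin{equation}\label{eq:kummer}
0\to\ZZ_p(1)\to\cT\to\ZZ_p\to 0
\end{equation}
whose class is the Kummer class of $q$. It induces a surjection $\pr\colon\Sym^k\cT(1)\to\ZZ_p(1)$.

Let $c$ be a cusp of $C$ above $s$, and let $\Qbar(C)_c$ be the completion of the function field at $c$. The valuation $\ord_c$ identifies $H^1(\Qbar(C)_c,\QQ_p(1))$ with $\QQ_p$. We define the \emph{residue} of $\alpha\in H_k(C)$ at $c$ to be
\[
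r_c(\alpha)=e_c^{-1}\ord_c(\pr\alpha)\in\QQ_p .
\]
With this normalization, residues are unchanged by pullback along a morphism of covers.

\begin{prop}\label{p:sequence}
For $k\geq 0$ there is a $G_K$-equivariant exact sequence
\begin{equation}\label{eq:MD}
0\to P_k(C)\to H_k(C)\xrightarrow{\ r\ }\QQ_p^{\{\mathrm{cusps}\}},
\end{equation}
in which the parabolic cohomology $P_k(C)$ is pure of weight $-k-1$. In particular, a Tate class is determined by its residues. If $k\geq1$ then $r$ is surjective.
\end{prop}

\begin{proof}
The local monodromy at $c$ acts on $\Sym^k\cV$ by a single unipotent Jordan block. Hence $\pr$ induces an isomorphism on the first cohomology of $\Qbar(C)_c$, and \eqref{eq:MD} is the usual localization sequence. Its next term is a twist of the geometric coinvariants of $\Sym^k\cV$. These vanish for $k\geq1$, because the monodromy is Zariski dense in $\SL_2$. Purity is \cite[Th\'eor\`eme 3.2.3]{Deligne}.
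\end{proof}

The Manin--Drinfeld property in weight $k+2\geq 3$ is the assertion that $r$ has a Galois equivariant section. For $Y(n)$ it holds in a strong form. Recall that $H_k(C)$ is a direct summand of $H^{k+1}(E^k_{\Qbar},\QQ_p(k+1))$, where $E^k$ is the fibre power over $C$.

\begin{thm}[Beilinson \cite{Beilinson}; see also \cite{HK}]\label{thm:beilinson}
Let $k\geq1$ and $C=Y(n)$. Every $\QQ$-valued function on the cusps is the residue of a class in $H_k(C)$ that comes from the motivic cohomology $H^{k+1}_{\mathcal M}(E^k_{\Qbar},\QQ(k+1))$ and whose de Rham realization is an Eisenstein series. Consequently $r$ maps $H_k(Y(n))^{\Ta}$ isomorphically onto $\QQ_p^{\{\mathrm{cusps}\}}$.
\end{thm}

\section{Linked cusps}\label{s:linked}

Let $C$ be a cover and let $s$ be a cusp of $X(n)$. For a finite place $v$ of $K$, let $\cO_v$ be the ring of integers of $K_v$. Put
\[
F=\Frac\cO_K[[z]],\qquad F_v=\Frac\cO_v[[z]] .
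\]
The morphism \eqref{eq:tate} embeds $K(X(n))$ in $F$, so we may form the \'etale $F$-algebra
\[
L_s=K(C)\otimes_{K(X(n))}F .
\]
The algebra $L_s\otimes_FK((z))$ is the product of the completions of $K(C)$ at the cusps above $s$, and the same holds with $K_v$ in place of $K$. Each of these cusps therefore belongs to exactly one field factor of $L_s$, and to exactly one field factor of $L_s\otimes_FF_v$.

\begin{dfn}
Two cusps above $s$ are \emph{linked} if they belong to the same factor of $L_s$. They are \emph{linked at $v$} if they belong to the same factor of $L_s\otimes_FF_v$.
\end{dfn}

We shall use the following form of Mumford's intersection pairing \cite{Mumford}.

\begin{lem}\label{l:mumford}
Let $A$ be a complete normal noetherian local domain of dimension two. Let $c$ be a prime of height one such that $A/c$ is a discrete valuation ring, with valuation $v$. Then there are an integer $\delta\geq1$ and a homomorphism $D\mapsto c\cdot D$, from the Weil divisors not involving $c$ to $\delta^{-1}\ZZ$, such that
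\begin{itemize}
\item[(a)] $c\cdot\dv(h)=v(h(c))$ whenever $\ord_c h=0$;
\item[(b)] $c\cdot D>0$ for every prime divisor $D\neq c$.
\end{itemize}
\end{lem}

\begin{proof}
By \cite{Lipman78} there is a resolution $X\to\Spec A$, and after a blowup we may assume that the closed fibre is a curve. This curve is connected, and its components $Z_i$ have a negative definite intersection matrix \cite[Lemma 14.1]{Lipman69}. Let $\delta$ be the absolute value of its determinant.

For a Weil divisor $D$ with strict transform $\widetilde D$, there are unique $x_i\in\delta^{-1}\ZZ$ such that $D^*=\widetilde D+\sum x_iZ_i$ is orthogonal to every $Z_i$. The map $\Spec A/c\to\Spec A$ lifts to $X$. Define $c\cdot D$ to be the degree of the pullback of $D^*$ along this lift. Then (a) holds because $\dv(h)^*$ is the divisor of $h$ on $X$.

If $D$ is prime, the numbers $\widetilde D\cdot Z_i$ are nonnegative and not all zero. The matrix $(-Z_i\cdot Z_j)$ is positive definite and indecomposable, and its entries off the diagonal are nonpositive. Its inverse therefore has positive entries. Hence every $x_i$ is positive, which gives (b).
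\end{proof}

\begin{thm}\label{thm:local}
Let $k\geq1$ and let $v$ be a finite place of $K$, possibly dividing $p$. Suppose that $\alpha\in H_k(C)$ is fixed by a decomposition group at $v$. Then $\alpha$ has the same residue at any two cusps that are linked at $v$.
\end{thm}

\begin{proof}
Let $L$ be a field factor of $L_s\otimes_FF_v$, of degree $d$ over $F_v$, and let $S$ be the set of cusps belonging to it. The integral closure $A$ of $\cO_v[[z]]$ in $L$ is finite over $\cO_v[[z]]$. It is therefore a complete normal local domain of dimension two. Its primes of height one are of three kinds.
\begin{itemize}
\item[(i)] The primes containing $z$. These are the cusps $c\in S$. We have $A/c=\cO_v$ and $\dv(z)=\sum_{c\in S}e_c\,c$.
\item[(ii)] The primes containing a uniformizer of $\cO_v$. Their residue fields are extensions of degree at most $d$ of $\kappa_v((z))$, where $\kappa_v$ is the residue field of $\cO_v$.
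\item[(iii)] The height one primes of $A[1/z]\otimes\QQ$.
\end{itemize}

\emph{Step 1: a vanishing symbol.} Since $k\geq1$, the sheaf $\Sym^k\cV$ has no geometric invariants. By the Hochschild--Serre sequence in continuous cohomology \cite{Jannsen88}, $\alpha$ comes from $H^1(C_{K_v},\Sym^k\cV(1))$. We may replace $\alpha$ by a nonzero integer multiple, so we assume that it comes from $H^1(C_{K_v},\Sym^k\cT(1))$.

As $C$ is finite over $Y(n)$ and $A$ is normal, the point $\Spec L\to C_{K_v}$ extends to $\Spec(A[1/z]\otimes\QQ)$. Over this scheme $E$ is the Tate curve. Pulling back $\alpha$ and applying $\pr$ gives a class
\[
a\in H^1\bigl(A[1/z]\otimes\QQ,\ \ZZ_p(1)\bigr).
\]
Choose a basis $u_0,u_1$ of the stalk of $\cT$ such that $u_0$ spans $\ZZ_p(1)$ and $u_1$ maps to $1$ in \eqref{eq:kummer}. Then $gu_1=u_1+\xi(g)u_0$, where $\xi$ is a Kummer cocycle of $q$. Hence
\[
gu_1^k\equiv u_1^k+k\,\xi(g)\,u_0u_1^{k-1}\pmod{u_0^2}.
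\]
So $\pr$ factors through an extension of $\ZZ_p(1)$ by $\ZZ_p(2)$ whose class is $k(q)=kn(z)$, where parentheses denote Kummer classes. The class $a$ lifts to this extension, and therefore $kn\,(z)\cup a=0$. After replacing $\alpha$ by $kn\alpha$ we have $(z)\cup a=0$.

Let $N$ be a power of $p$. Choose $f\in L^\times$ whose Kummer class modulo $N$ is $a$. By the definition of the residues $r_c=r_c(\alpha)$,
\begin{equation}\label{eq:ordf}
\ord_cf\equiv e_cr_c\pmod N\qquad(c\in S).
\end{equation}
The Merkurjev--Suslin theorem \cite{MS} states that $K_2(L)/N\to H^2(L,\mu_N^{\otimes2})$ is an isomorphism. Hence $\{f,z\}$ is divisible by $N$ in $K_2(L)$. At every height one prime $P$ of $A$, the tame symbol
\[
\pm\, f^{\ord_Pz}z^{-\ord_Pf}\bmod P
\]
is thus an $N$th power in the residue field.

\emph{Step 2: the divisor of $f$.} If $P$ is of kind (iii), then $N$ divides $\ord_Pf$ because $a$ is unramified at $P$. If $P$ is of kind (ii), then $z^{\ord_Pf}$ is an $N$th power in a local field in which $z$ has valuation between $1$ and $d$. So $N$ divides $d!\ord_Pf$. We may therefore write
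\[
\dv(f)=\sum_{c\in S}(\ord_cf)\,c+D,
\]
where $D$ involves no cusp and $d!\,D$ is divisible by $N$.

\emph{Step 3: the Laplace equation.} Fix $c\in S$ and put $h=f^{e_c}z^{-\ord_cf}$. Up to sign, $h(c)$ is the tame symbol at $c$, so $N$ divides $v(h(c))$. On the other hand, Lemma \ref{l:mumford}(a) gives
\[
v(h(c))=\sum_{c'\in S\smallsetminus\{c\}}\bigl(e_c\ord_{c'}f-e_{c'}\ord_cf\bigr)(c\cdot c')+e_c\,(c\cdot D).
\]
Multiply by $\delta\,d!$, and use Step 2 and \eqref{eq:ordf}. The result is
\[
\delta\,d!\sum_{c'\neq c}e_ce_{c'}(c\cdot c')(r_{c'}-r_c)\equiv0\pmod N .
\]
The left side does not depend on $N$. Hence
\begin{equation}\label{eq:laplace}
\sum_{c'\neq c}e_{c'}(c\cdot c')(r_{c'}-r_c)=0\qquad\text{for all }c\in S .
\end{equation}

By Lemma \ref{l:mumford}(b), the coefficients $e_{c'}(c\cdot c')$ are positive rational numbers. A real solution of \eqref{eq:laplace} is constant, as one sees at a cusp where it is largest. The rank of a rational matrix is the same over $\mathbf R$ and over $\QQ_p$, so a $\QQ_p$-valued solution is constant too.
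\end{proof}

\begin{thm}\label{thm:global}
Let $C$ be a cover and $k\geq1$. A class $\alpha\in H_k(C)$ fixed by $G_K$ has the same residue at any two linked cusps.
\end{thm}

\begin{proof}
Fix $s$ and a value $t\in\QQ_p$. Let $\epsilon\in L_s\otimes_FK((z))$ be the idempotent supported on the cusps above $s$ at which the residue of $\alpha$ is $t$. We must show that $\epsilon\in L_s$.

By Theorem \ref{thm:local}, for every $v$ the image of $\epsilon$ in $L_s\otimes_FK_v((z))$ lies in $L_s\otimes_FF_v$. Let $b\in L_s$ be integral over $\cO_K[[z]]$. Then $\epsilon b$ is integral over $\cO_v[[z]]$, so its trace lies in $\cO_v[[z]]$. This trace is a single element of $K((z))$ and $v$ is arbitrary. It therefore lies in $\cO_K[[z]]\subseteq F$. The elements $b$ span $L_s$ over $F$ and the trace form is nondegenerate. Hence $\epsilon\in L_s$.
\end{proof}

\begin{cor}\label{c:field}
Suppose that $L_s$ is a field for every cusp $s$ of $X(n)$ and every sufficiently large $K$. Then pullback gives $H_k(C)^{\Ta}=H_k(Y(n))^{\Ta}$ for all $k\geq1$.
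\end{cor}

\begin{proof}
A Tate class on $C$ is fixed by $G_K$ once $K$ is large. By Theorem \ref{thm:global}, its residue is constant above each $s$. By Theorem \ref{thm:beilinson}, some Tate class on $Y(n)$ has the same residues. Proposition \ref{p:sequence} shows that the two classes agree.
\end{proof}

\section{Tate classes over noncongruence modular curves}\label{s:noncong}

Let $\Gamma\subseteq\SL_2(\ZZ)$ have finite index, and let $\Gamma'$ be the intersection of its conjugates. Choose $n\geq3$ such that $T^n\in\Gamma'$ and $\Gamma(n)$ lies in the congruence closure of $\Gamma'$. Put
\[
\Delta=\Gamma'\cap\Gamma(n).
\]
Then $\Delta$ is normal in $\SL_2(\ZZ)$, its congruence closure is $\Gamma(n)$, and $\Gamma\,\Gamma(n)=\Gc$. The curve $Y_\Delta=\Delta\backslash\uhp$ is an \'etale Galois cover of $Y(n)$ with group $G=\Gamma(n)/\Delta$. It is unramified at the cusps, because $\Delta$ contains every conjugate of $T^n$.

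Take $K$ so large that $Y_\Delta$ and the action of $\SL_2(\ZZ)/\Delta$ on $E\to Y_\Delta$ are defined over $K$. The cohomology of the modular orbifold of $\Gamma$ is
\[
H_k(\Gamma)=H_k(Y_\Delta)^{\Gamma/\Delta}\cong H^1(\Gamma,\Sym^k\QQ_p^2).
\]
For $k\geq1$, taking invariants in \eqref{eq:MD} gives an exact sequence of $G_K$-modules
\begin{equation}\label{eq:MDGamma}
0\to P_k(\Gamma)\to H_k(\Gamma)\to\QQ_p^{\varepsilon_k(\Gamma)}\to0 .
\end{equation}
Here $\varepsilon_k(\Gamma)$ is the dimension of the space of Eisenstein series of weight $k+2$. For even $k$ it is the number of cusps. For odd $k$ it is the number of regular cusps if $-1\notin\Gamma$, and zero otherwise.

\begin{thm}[Calegari--Dimitrov--Tang \cite{CDT}]\label{thm:CDT}
Let $g$ be a modular function for a subgroup of finite index in $\SL_2(\ZZ)$, holomorphic on $\uhp$. If the Fourier expansion of $g$ at some cusp lies in $\cO_K((q^{1/n}))$, then $g$ is invariant under a congruence subgroup.
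\end{thm}

This is Theorem 1.0.1 of \cite{CDT}, with the extension to number fields recorded there. One moves the cusp to $\infty$ and multiplies by a power of $\eta^{24}$ to remove the pole.

\begin{prop}\label{p:linked}
For the cover $Y_\Delta\to Y(n)$, each algebra $L_s$ is a field.
\end{prop}

\begin{proof}
The algebra $L_s$ is Galois over $F$ with group $G$. Let $\Lambda/\Delta\subseteq G$ be the stabilizer of one of its field factors. Then the algebra of invariants $K(Y_\Lambda)\otimes_{K(X(n))}F$ has a factor equal to $F$. In other words, the Fourier expansion at some cusp above $s$ maps $K(Y_\Lambda)$ into $F$.

Choose a generator $g$ of $K(Y_\Lambda)$ over $K(j)$ that is integral over $\cO_K[j]$. It is holomorphic on $\uhp$. Its expansion lies in $F$ and is integral over the normal ring $\cO_K((z))$, so it lies in that ring. By Theorem \ref{thm:CDT}, the stabilizer $\pm\Lambda$ of $g$ is a congruence subgroup. Hence so is $\Lambda=\pm\Lambda\cap\Gamma(n)$. But $\Lambda$ contains $\Delta$, whose congruence closure is $\Gamma(n)$. Therefore $\Lambda=\Gamma(n)$. Since $G$ permutes the factors of $L_s$ transitively, there is only one.
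\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma\subseteq\SL_2(\ZZ)$ have finite index, let $k\geq1$, and let $p$ be any prime. Then restriction is an isomorphism
\[
H_k(\Gc)^{\Ta}\xrightarrow{\ \sim\ }H_k(\Gamma)^{\Ta}.
\]
This space has dimension $\varepsilon_k(\Gc)$ and is spanned by Eisenstein symbols.
\end{thm}

\begin{proof}
Proposition \ref{p:linked} and Corollary \ref{c:field} give $H_k(\Delta)^{\Ta}=H_k(\Gamma(n))^{\Ta}$. Take invariants under $\Gamma$ and use $\Gamma\,\Gamma(n)=\Gc$. The last assertion follows from Theorem \ref{thm:beilinson}.
\end{proof}

\begin{cor}\label{c:split}
For $k\geq 1$ and every sufficiently large number field $K$, the connecting map
\[
\QQ_p^{\varepsilon_k(\Gamma)}\longrightarrow H^1(G_K,P_k(\Gamma))
\]
of \eqref{eq:MDGamma} has rank $\varepsilon_k(\Gamma)-\varepsilon_k(\Gc)$. In particular, $\Gamma$ has the Manin--Drinfeld property in weight $k+2$ if and only if $\varepsilon_k(\Gamma)=\varepsilon_k(\Gc)$.
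\end{cor}

\begin{proof}
For large $K$, the kernel of the connecting map is the isomorphic image of $H_k(\Gamma)^{\Ta}$.
\end{proof}

\subsection{Kuga--Sato varieties}

Let $U$ be a smooth variety over a number field $K$. The Beilinson--Tate conjecture, in the form given by Jannsen \cite[5.19]{Jannsen90}, predicts that the maps
\begin{equation}\label{eq:BT}
H^i_{\mathcal M}(U,\QQ(m))\otimes\QQ_p\longrightarrow H^i(U_{\Qbar},\QQ_p(m))^{G_K}
\end{equation}
are surjective.

\begin{thm}\label{thm:BT}
Let $\Gamma\subseteq\SL_2(\ZZ)$ be torsion-free of finite index. Let $U$ be a model over a number field of a fibre power $E^d$ of the universal elliptic curve over $\Gamma\backslash\uhp$. Then \eqref{eq:BT} is surjective for all $i$, $m$ and $p$.
\end{thm}

\begin{proof}
Both sides admit transfers along finite \'etale maps. We may therefore enlarge $K$ and replace $\Gamma$ by $\Delta$. Write $\pi\colon U\to C=Y_\Delta$ and $R^i=R^i\pi_*\QQ_p$. Since $C$ is affine, there is an exact sequence
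\[
0\to H^1(C_{\Qbar},R^{i-1}(m))\to H^i(U_{\Qbar},\QQ_p(m))\to H^0(C_{\Qbar},R^i(m))\to0 .
\]
By the invariant theory of $\SL_2$, the monodromy invariants in the cohomology of a fibre of any power of $E$ are spanned by products of the classes of the divisors $x_a=0$ and $x_a=x_b$. We use this twice.

First, a nonzero Tate class in the right hand term requires $i=2m$, and it then lifts to a combination of algebraic cycles. So it suffices to treat the left hand term.

Second, $R^{i-1}(m)$ is a direct sum of sheaves $\Sym^k\cV(b+1)$, and each inclusion is induced by a $\QQ_p$-linear combination of algebraic correspondences from $E^k$ to $E^d$ over $C$. These correspondences act on motivic cohomology. So it suffices to treat the Tate classes in $H_k(C)(b)$.

If $b=0$ and $k\geq1$, they are spanned by Eisenstein symbols, by Theorem \ref{thm:main}.

Suppose that $b=k=0$, and let $J$ be the Jacobian of the compactified curve. By Kummer theory and the Mordell--Weil theorem, the residue divisor of a $G_K$-invariant class vanishes in $J(K)\otimes\QQ_p$. The class is therefore a combination of classes of units.

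If $b\neq0$, a Tate class has zero residues, so it lies in $P_k(C)(b)$. By the Eichler--Shimura isomorphism, the pure motive $P_k(C)$ has only the Hodge types $(0,-k-1)$ and $(-k-1,0)$; see \cite{Scholl85} for noncongruence groups. No twist of it has a component of type $(0,0)$. By purity and the Hodge--Tate decomposition \cite{Faltings}, no twist of it has a nonzero Tate class.
\end{proof}

\begin{rmk}\label{r:nonmodular}
When $i=m\geq1$, the parabolic terms in this proof have weight $-m$, and Hodge types are not needed. So \eqref{eq:BT} is surjective for $i=m$ over every cover satisfying the hypothesis of Corollary \ref{c:field}.
\end{rmk}

\section{Vector valued modular forms}\label{s:vvmf}

Let $f$ be a modular form of weight $k+2$ on $\Gamma$. Its Eichler integral
\[
I(\tau)=\int_{\tau_0}^{\tau}f(w)(X-wY)^k\,dw
\]
satisfies $I(\gamma\tau)=\gamma I(\tau)+\varphi(\gamma)$ for a cocycle $\varphi$ with values in $\Sym^k$. Thus the column vector with entries $I$ and $1$ transforms in weight zero under
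\[
\rho_\varphi(\gamma)=\begin{pmatrix}\Sym^k\gamma&\varphi(\gamma)\\0&1\end{pmatrix}.
\]

The same formula defines a $p$-adic representation for each $\varphi\in H_k(\Gamma)$. It preserves a lattice, so it extends to the profinite completion of $\Gamma$, on which $G_K$ acts by outer automorphisms. In the spirit of \cite{Litt}, call a $p$-adic representation \emph{arithmetic} if its isomorphism class is fixed by an open subgroup of $G_K$. The monodromy on the cohomology of a family of varieties defined over $\Qbar$ has this property. Call $\rho_\varphi$ \emph{noncuspidal} if $\varphi\notin P_k(\Gamma)$.

\begin{thm}\label{thm:arith}
Let $k\geq1$. A noncuspidal representation $\rho_\varphi$ of $\Gamma$ is arithmetic if and only if $\varphi$ is a $\QQ_p$-linear combination of Eisenstein symbols of $\Gc$. In that case $\rho_\varphi$ extends to $\Gc$.
\end{thm}

\begin{proof}
The representations $\Sym^k$ and $1$ are absolutely irreducible and distinct. Isomorphism classes of nonsplit extensions therefore correspond to lines in $H_k(\Gamma)$, compatibly with the action of $G_K$. A line outside $P_k(\Gamma)$ injects into the trivial module in \eqref{eq:MDGamma}. It is thus stable under an open subgroup exactly when it consists of Tate classes. Now apply Theorem \ref{thm:main}.
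\end{proof}

We turn to Fourier coefficients. By an Eisenstein series we mean a holomorphic form orthogonal to the cusp forms. The \emph{period conjecture} asserts that, for each Nori motive over $\Qbar$, the Betti--de Rham comparison isomorphism is $\Qbar$-Zariski dense in the torsor of periods \cite[Chapter 13]{HMS}.

\begin{prop}\label{p:periods}
Assume the period conjecture. Let $f$ be an Eisenstein series of weight $k+2\geq3$ on $\Gamma$ such that $f|\gamma$ has rational constant term for every $\gamma\in\SL_2(\ZZ)$. If the Fourier coefficients of $f$ are algebraic, then $f$ is modular for $\Gc$.
\end{prop}

\begin{proof}
Let $H$ be the summand of the Nori motive $H^{k+1}(E^k)(k+1)$ with realization $H_k(\Delta)$. It is an extension of a trivial motive by a pure motive $P$ with Hodge types $(0,-k-1)$ and $(-k-1,0)$. Since its coefficients are algebraic, $f$ defines a class $x\in F^0H_{\mathrm{dR}}$ over $\Qbar$.

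The Betti image of $x$ is real. Indeed, averaging $\int_{\bar\tau}^{\tau}(X-wY)^kdw$ over the cosets that define $f$ gives an equivariant primitive for the imaginary part of $f(\tau)(X-\tau Y)^kd\tau$.

Let $H'$, $P'$, $x'$ be obtained from $H$, $P$, $x$ by applying complex conjugation to $\Qbar$. Conjugation of complex points gives a $\QQ$-linear isomorphism $\iota\colon H_B\to H'_B$. It carries $P_B$ to $P'_B$ and interchanges the two Hodge types. With the appropriate sign for $\iota$, the reality of $x$ says that $\iota x=x'$. This is an algebraic relation among the periods of $H\oplus H'$. Let $\mathcal G$ be the group of complex points of the motivic Galois group of $H\oplus H'$. The period conjecture gives
\[
\iota(gx)=gx'\qquad(g\in\mathcal G).
\]

Let $\mathcal U\subseteq\mathcal G$ be the normal subgroup acting trivially on $P\oplus P'$. It is a vector group, and the vectors $(ux-x,\,ux'-x')$ with $u\in\mathcal U$ form a $\mathcal G$-stable subspace of $(P_B\oplus P'_B)\otimes\CC$. This subspace is therefore the sum of its Hodge components. It also lies in the graph of $\iota$, which interchanges the Hodge types. So it is zero, and $\mathcal U$ fixes $x$.

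Deligne's splitting of the weight filtration is given by a cocharacter of $\mathcal G$, and $\mathcal G$ is generated by $\mathcal U$ and the centralizer of this cocharacter. The centralizer acts trivially on the weight zero space. That space contains $x$, since $x$ is real and lies in $F^0$. Hence $\mathcal G$ fixes $x$, and $x$ lies in the largest trivial submotive of $H$. The $p$-adic realization of this submotive consists of Tate classes. By Theorem \ref{thm:main} it is fixed by $\Gamma(n)$. So $f$ is invariant under $\Gamma\,\Gamma(n)=\Gc$.
\end{proof}

\section{Examples and counterexamples}\label{s:examples}

Subgroups of $\PSL_2(\ZZ)$ are identified here with their preimages in $\SL_2(\ZZ)$.

\subsection{The subgroups of index seven}
The noncongruence subgroups of index seven in $\PSL_2(\ZZ)$ have genus zero and two cusps \cite{FF}. Since the index is prime, their congruence closure is the full modular group. In each even weight at least four they have two independent Eisenstein series. By Theorem \ref{thm:main}, the Tate classes are only the multiples of the class of level one, and \eqref{eq:MDGamma} never splits.

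These groups also show that the hypothesis $k\geq1$ is necessary. A Hauptmodul with its zero at one cusp and its pole at the other has a nonzero Kummer class in $H_0(\Gamma)^{\Ta}$, whereas $H_0(\SL_2(\ZZ))=0$.

\subsection{Fermat groups}
Let $\ell\geq5$ be prime, and let $\Gamma\subseteq\Gamma(2)$ be the group that uniformizes the Fermat curve of degree $\ell$. It has $3\ell$ cusps, and $\Gamma(2)/\Gamma\cong(\ZZ/\ell\ZZ)^2$. The congruence completion of $\Gamma(2)$ has no quotient of order $\ell$, so $\Gc=\Gamma(2)$. Rohrlich \cite{Rohrlich} proved that $\Gamma$ satisfies the Manin--Drinfeld theorem in weight two. In every even weight at least four, by contrast, the obstruction in Corollary \ref{c:split} has rank $3\ell-3$.

\subsection{Groups with one cusp}
If $\Gamma\subseteq\PSL_2(\ZZ)$ has a single cusp, then so does $\Gc$, and \eqref{eq:MDGamma} splits in every weight. There are noncongruence groups of this kind, such as the group of index nine and genus one in \cite{BMR}. Thus the Manin--Drinfeld property for $\Gamma$ alone, even in all weights, does not force $\Gamma$ to be a congruence subgroup.

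\subsection{A family of nonmodular elliptic surfaces}
The universal curve over $Y(3)$ is the Hesse pencil $X^3+Y^3+Z^3=3\mu XYZ$, with $\mu^3\neq1$. Let $b\geq2$ be prime to $3$, and let $C$ be the cover given by $\mu=t^b$. It is ramified over $\mu=0$, so Theorem \ref{thm:CDT} does not apply to it. We check the hypothesis of Corollary \ref{c:field} directly.

There is only one cusp above $\mu=\infty$. At a cusp $\mu=\omega$ with $\omega^3=1$, the formula
\[
j=\frac{27\mu^3(\mu^3+8)^3}{(\mu^3-1)^3}
\]
gives $\mu=\omega(1+9\zeta z+\cdots)$, where $\zeta^3=1$. This series lies in the normal ring $\cO_K[1/3][[z]]$, whose fraction field contains $F$. If $\mu$ had an $\ell$th root in $F$ for a prime $\ell\mid b$, that root would lie in the same ring. This is impossible, because its coefficient of $z$ would be $9/\ell$ times a root of unity. By Kummer theory, $L_s=F[t]/(t^b-\mu)$ is a field once $K$ contains the $b$th roots of unity.

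It follows that $H_k(C)^{\Ta}$ has dimension $4$ for every $k\geq1$, although $C$ has $3b+1$ cusps. By Remark \ref{r:nonmodular}, Beilinson's Tate conjecture for $K_2$ holds at every prime $p$ for the surfaces
\[
X^3+Y^3+Z^3=3t^bXYZ,\qquad t^{3b}\neq1 .
\]

\end{document}
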